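\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{sub}[theorem]{}

\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Equidimensional derived embeddings]{Equidimensional derived embeddings into varieties of general type}
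\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fully faithful functors between derived categories of smooth complex projective varieties of equal dimension. We show that they preserve neither the Kodaira dimension nor uniruledness: for every $n\geq 90$, the derived category of $(\PP^1)^n$ embeds into that of an $n$-dimensional variety of general type. The analogous statement holds for the product of any smooth projective variety with $(\PP^1)^{90}$. We also prove that if the source of an equidimensional embedding is not uniruled, then its image contains the structure sheaf of a general point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the question of what two smooth complex projective varieties $X$ and $Y$ have in common if there is a fully faithful functor $D^b(Y)\to D^b(X)$. For equivalences, much is known. By a theorem of Orlov \cite{Orl03}, the canonical rings of $X$ and $Y$ are isomorphic, so their Kodaira dimensions agree. By a theorem of Kawamata \cite{Kaw02}, the varieties are birational, and even $K$-equivalent, if $K_Y$ or $-K_Y$ is big. For fully faithful functors, Olander \cite{Ola21} proved that $\dim Y\leq\dim X$. In the case of equality we speak of an \emph{equidimensional embedding}.

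The familiar equidimensional embeddings are composed of equivalences and of functors attached to blow-ups and flips, none of which changes the canonical ring. This raises the problem of whether the invariance of the Kodaira dimension extends to all equidimensional embeddings. When $K_Y$ or $-K_Y$ is big, Kawamata \cite[Question 2.6]{Kaw17} has asked more precisely whether $X$ and $Y$ are birational, with $K_Y\leq K_X$ on a common model. There are positive results in the presence of canonical forms. If $p_g(X)>0$, then by Kawatani and Okawa \cite{KO15} one component of any semi-orthogonal decomposition of $D^b(X)$ contains the structure sheaf of a general point. If $K_Y$ is ample and $p_g(Y)>0$, then $X$ and $Y$ are birational by Li, Lin and Zhao \cite[Theorem 4.1]{LLZ24}.

We show that in general the Kodaira dimension can jump from its smallest value to its largest.

\begin{theorem*}[\ref{main}]
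Let $Z$ be a smooth projective variety, possibly a point.
\begin{enumerate}[(i)]
\item There exist a smooth projective variety $X$ of general type with $\dim X=\dim Z+90$ and a fully faithful functor $D^b(Z\times(\PP^1)^{90})\to D^b(X)$.
\item For every $k\geq1$ there exist an integer $n$, independent of $Z$, and a smooth projective variety $X$ of general type with $\dim X=\dim Z+n$, such that $D^b(X)$ contains $k$ pairwise completely orthogonal admissible subcategories equivalent to $D^b(Z\times(\PP^1)^n)$.
\end{enumerate}
\end{theorem*}

In particular, Kawamata's question has a negative answer for the toric Fano variety $(\PP^1)^n$ whenever $n\geq90$: the target need not even be uniruled. Part (ii) shows that a semi-orthogonal decomposition can have any number of components which are derived categories of varieties of the full dimension. The opposite implication, from an inequality of canonical divisors to an embedding, has recently been disproved by Zhang and Zhang \cite{ZZ26}.

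Our second result shows that the behaviour in (ii) is confined to uniruled sources. It gives the conclusion of Kawatani and Okawa with no assumption on $p_g$.

\begin{theorem*}[\ref{points}]
Let $\Phi:D^b(Y)\to D^b(X)$ be an equidimensional embedding. If $Y$ is not uniruled, then $\OO_x$ belongs to the image of $\Phi$ for all $x$ in a dense open subset of $X$.
\end{theorem*}

Let us describe the construction behind the first theorem. On the plane quintic $C=\{y^5=f(u,v)\}$ there is an exceptional pair of $\mu_5$-equivariant line bundles which generates a copy of $D^b(\PP^1)$. The points of $\PP^1$ correspond to vector bundles of rank two. Unlike the copy pulled back from $C/\mu_5$, this one is semi-orthogonal to its own twist by a character $\xi$ of $\mu_5$. Taking products, we embed $D^b((\PP^1)^n)$ into the $\mu_5^n$-equivariant derived category of $C^n$. The embedding survives restriction to a subgroup $G\subset\mu_5^n$ if every nontrivial character of $\mu_5^n/G$ has $\xi$ among its components. The device of making every character acyclic on some factor is known from other abelian covers of products, see e.g.\ \cite{GS13,DJL17}. Here we apply it to all morphisms of a subcategory at once.

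As an example, take $n=4$ and the subgroup given, in additive notation, by $g_1+2g_2+3g_3+4g_4=0$. The relevant characters are $(\xi^t,\xi^{2t},\xi^{3t},\xi^{4t})$, and for $t\not\equiv0\pmod 5$ one entry equals $\xi$. Hence the derived category of the stack $[C^4/G]$ contains $D^b((\PP^1)^4)$. This does not yet prove the theorem, because the element $(1,2,0,0)$ gives $C^4/G$ a non-canonical singularity. We will see that for large $n$ one can choose $G$ such that $C^n/G$ is moreover terminal. Then a resolution is of general type, and the toric minimal model program, together with a theorem of Kawamata \cite{Kaw05}, carries the embedding over to it.

\smallskip
\paragraph{\bf Overview}
Section \ref{generalities} fixes notation. The exceptional pair is constructed in Section \ref{quintic} and the subgroups $G$ in Section \ref{gale}. In Section \ref{quotients} we pass to the quotient and to its resolution, and the main theorem follows in Section \ref{mainsection}. Section \ref{nonuniruled}, which is independent of the construction, treats sources which are not uniruled. The toric facts we use are recalled in an appendix.

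\section{Conventions and generalities}\label{generalities}

\begin{sub}[\bf Standing conventions]
We work over $\C$. Varieties are irreducible and points are closed. Functors between derived categories are exact and $\C$-linear, and operations on complexes are derived. We write $\Hom^\bullet(\sh E,\sh F)=\bigoplus_i\Hom(\sh E,\sh F[i])$. Two subcategories are \emph{completely orthogonal} if $\Hom^\bullet$ vanishes between them in both directions.

We set $\F=\Z/5\Z$ and identify it with the group $\mu$ of fifth roots of unity by $g\mapsto\exp(2\pi ig/5)$. The representative of $g\in\F$ in $\{0,\dots,4\}$ is denoted by $\bar g$.
\end{sub}

\begin{sub}\label{criterion}
A functor is fully faithful if it is bijective on $\Hom^\bullet$ between the members of a set of objects which generates its source under shifts, cones and direct summands. The sheaves $\OO(-1)$ and $\OO$ generate $D^b(\PP^1)$ in this sense. The derived category of a product of smooth projective varieties is generated by external tensor products. A fully faithful functor between derived categories of smooth projective varieties has both adjoints, so its image is admissible, and by Orlov's theorem it is given by a Fourier--Mukai kernel \cite[Chapter 5]{Huy06}.
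\end{sub}

\begin{sub}\label{equivariant}
Let a finite abelian group $\Gamma$ act on a smooth projective variety $W$. We write $D^b_\Gamma(W)$ for the derived category of the stack $[W/\Gamma]$. Its morphisms are the invariants $\Hom^\bullet_\Gamma(\sh E,\sh F)=\Hom^\bullet(\sh E,\sh F)^\Gamma$. In particular, the K\"unneth formula holds for a product of groups acting on a product of varieties. For a subgroup $G\subset\Gamma$, decomposing into characters gives
\begin{equation}\label{restriction}
\Hom^\bullet_G(\sh E,\sh F)=\bigoplus_{\chi|_G=1}\Hom^\bullet_\Gamma(\sh E,\sh F\otimes\chi).
\end{equation}
On morphisms, the restriction functor $D^b_\Gamma(W)\to D^b_G(W)$ is the inclusion of the summand $\chi=1$.
\end{sub}

\section{An exceptional pair on a plane quintic}\label{quintic}

\begin{sub}
Let $f(u,v)$ be a binary quintic with distinct roots and let $C\subset\PP^2$ be the smooth curve $y^5=f(u,v)$, which has genus $6$. The group $\mu$ acts by scaling $y$. The quotient map $\rho:C\to\PP^1$ is totally ramified at the five fixed points $x_1,\dots,x_5$ and \'etale elsewhere. Thus $[C/\mu]$ is a weighted projective line in the sense of \cite{GL87}.

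For $D=\sum a_jx_j$ we give $\OO_C(D)$ its natural linearization as a sheaf of rational functions. An invariant function of order $m$ at $\rho(x_j)$ has order $5m$ at $x_j$. Therefore
\begin{equation}\label{floor}
H^\bullet(C,\OO_C(D))^\mu\simeq H^\bullet\big(\PP^1,\OO(d(D))\big),\qquad\text{where } d(D)=\sum_j\lfloor a_j/5\rfloor.
\end{equation}
\end{sub}

\begin{sub}
We use the two divisors
\[
A=x_1-x_2-x_3-x_4,\qquad M=x_1+x_2+x_3+x_4-4x_5,
\]
and put $\sh A=\OO_C(A)$. If $\ell(u,v)$ is a linear form vanishing at $\rho(x_5)$, then $M$ is the divisor of $y/\ell$. Hence $\OO_C(M)\simeq\OO_C\otimes\xi$, where $\xi$ is the character by which $\mu$ acts on $\ell/y$. This character generates the character group of $\mu$.
\end{sub}

\begin{lemma}\label{table}
\begin{enumerate}[(i)]
\item The objects $\OO_C,\sh A$ form an exceptional pair in $D^b_\mu(C)$, and $\Hom^\bullet_\mu(\OO_C,\sh A)$ is two-dimensional and concentrated in degree $1$.
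\item $\Hom^\bullet_\mu(\sh E,\sh F\otimes\xi)=0$ for all $\sh E,\sh F\in\{\OO_C,\sh A\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{floor} to the following divisors. The left half gives (i) and the right half gives (ii).
\[
\begin{array}{c|c|c||c|c|c}
D&(a_1,\dots,a_5)&d(D)&D&(a_1,\dots,a_5)&d(D)\\ \hline
0&(0,0,0,0,0)&0&M&(1,1,1,1,-4)&-1\\
A&(1,-1,-1,-1,0)&-3&M+A&(2,0,0,0,-4)&-1\\
-A&(-1,1,1,1,0)&-1&M-A&(0,2,2,2,-4)&-1
\end{array}
\]
\end{proof}

\begin{sub}
Let $\mu$ act on $\PP^1\times C$ through the second factor. The space
\[
\Ext^1_\mu\big(\OO(-1)\boxtimes\OO_C,\ \OO\boxtimes\sh A\big)=H^0(\PP^1,\OO(1))\otimes H^1(C,\sh A)^\mu
\]
is a tensor product of two planes. We choose a tensor $e$ of rank two in it and form the extension
\[
0\longrightarrow\OO\boxtimes\sh A\longrightarrow\sh U\longrightarrow\OO(-1)\boxtimes\OO_C\longrightarrow0.
\]
Let $\Phi_C:D^b(\PP^1)\to D^b_\mu(C)$ be the functor with kernel $\sh U$.
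\end{sub}

\begin{proposition}\label{curve}
The functor $\Phi_C$ is fully faithful, and
\[
\Hom^\bullet_\mu(\Phi_C\sh E,\Phi_C\sh F\otimes\xi)=0\qquad\text{for all }\sh E,\sh F\in D^b(\PP^1).
\]
\end{proposition}

\begin{proof}
The defining sequence gives $\Phi_C(\OO(-1))\simeq\OO_C[-1]$ and $\Phi_C(\OO)\simeq\sh A$. So the vanishing follows from Lemma \ref{table} (ii). By \ref{criterion} and Lemma \ref{table} (i), for full faithfulness it remains to show that the map of planes
\[
\Hom(\OO(-1),\OO)\longrightarrow\Hom_\mu(\OO_C[-1],\sh A)
\]
is injective. Let $s$ be a nonzero section of $\OO(1)$, with zero $z\in\PP^1$. The cone of $\Phi_C(s)$ is $\Phi_C(\OO_z)=\sh U|_{z\times C}$. This is the extension of $\OO_C$ by $\sh A$ with class $e(z)$, and $e(z)\neq0$ because $e$ has rank two. Consequently it has no nonzero invariant section. It is therefore not isomorphic to $\sh A\oplus\OO_C$, and $\Phi_C(s)\neq0$.
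\end{proof}

\section{Vector configurations and their Gale duals}\label{gale}

\begin{sub}
A configuration of vectors $u_0,\dots,u_n\in\F^r$ determines two subspaces of $\F^{n+1}$, the space of its linear relations and the space of values of linear forms:
\[
G=\Big\{g\ \Big|\ \sum_ig_iu_i=0\Big\},\qquad G^\perp=\big\{(\psi(u_0),\dots,\psi(u_n))\ \big|\ \psi\in(\F^r)^*\big\}.
\]
They are Gale dual, that is, each is the annihilator of the other under the standard pairing. We regard $G$ as a subgroup of $\Gamma=\mu^{n+1}$. For $t\in\F^{n+1}$ let $\xi^t=(\xi^{t_0},\dots,\xi^{t_n})$ be the corresponding character of $\Gamma$. It is trivial on $G$ if and only if $t\in G^\perp$.

The index $0$ is reserved for the factor $Z$ of the main theorem. The space $G$ will control singularities and $G^\perp$ will control morphisms.
\end{sub}

\begin{definition}
\begin{enumerate}[(i)]
\item A vector $t\in\F^{n+1}$ is \emph{acyclic} if $t_i=1$ for some $i$ with $1\leq i\leq n$.
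\item The configuration is \emph{blocking} if every nonzero $t\in G^\perp$ is acyclic.
\item The configuration is \emph{terminal} if $\sum_i\bar g_i\geq6$ for every nonzero $g\in G$.
\item Vectors $c_1,\dots,c_k\in\F^{n+1}$ are \emph{separated} if for $a\neq b$ all elements of $c_b-c_a+G^\perp$ are acyclic.
\end{enumerate}
\end{definition}

These conditions can be met by the usual counting argument from coding theory.

\begin{proposition}\label{existence}
For $n=90$ there exists a terminal blocking configuration. For every $k$ and all sufficiently large $n$ there exists a terminal blocking configuration with $k$ separated vectors.
\end{proposition}

\begin{proof}
Choose $u_0,\dots,u_n\in\F^r$ and $c_1,\dots,c_k\in\F^{n+1}$ independently and uniformly at random.

There are at most $\binom{n+6}{5}$ vectors $g\neq0$ with $\sum\bar g_i\leq5$, and each of them lies in $G$ with probability $5^{-r}$. A uniformly distributed vector of $\F^{n+1}$ fails to be acyclic with probability $(4/5)^n$. The vector $(\psi(u_i))_i$ is uniformly distributed for every $\psi\neq0$, and so is $c_b-c_a+(\psi(u_i))_i$ for every $\psi$ and $a\neq b$. These are at most $k^25^r$ vectors. So all conditions hold with positive probability if
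\[
\binom{n+6}{5}\,5^{-r}+k^2\,5^r\,(4/5)^n<1.
\]
Note that $(4/5)^{10}<1/9$. For $(n,r,k)=(90,12,1)$ the left hand side is thus less than
\[
\frac{61\,124\,064}{244\,140\,625}+\frac{244\,140\,625}{387\,420\,489}<0.26+0.64<1.
\]
For arbitrary $k$ take $r=\lfloor n/10\rfloor$. The second term is at most $k^2(5/9)^{n/10}$, and both terms tend to zero as $n$ grows.
\end{proof}

\begin{example}\label{bch}
At the cost of a larger $n$, a BCH code gives an explicit configuration. We omit $u_0$, as we will do when $Z$ is a point, and take the $624$ vectors
\[
u_a=(a,a^2,a^3,a^4)\in\F_{625}^4\simeq\F^{16},\qquad a\in\F_{625}^\times.
\]
A relation $\sum g_au_a=0$ with $g_a\in\F$ also gives $\sum g_aa^5=0$ by Frobenius. By the Vandermonde determinant, a nonzero relation has at least six terms, so the configuration is terminal.

A nonzero linear form takes the values $\operatorname{Tr}P(a)$, where $\operatorname{Tr}$ is the trace to $\F$ and $P\neq0$ is a polynomial of degree at most $4$ with $P(0)=0$. By Weil's bound \cite[Theorem 5.38]{LN97}, the sum of a nontrivial additive character over the values of $P$ has absolute value at most $3\sqrt{625}=75$. Hence $\operatorname{Tr}P(a)=1$ has at least $(625-4\cdot75)/5>0$ solutions, and these are nonzero. So the configuration is blocking.
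\end{example}

\section{Quotients and their resolutions}\label{quotients}

\begin{sub}\label{setup}
Let $Z$ be a smooth projective variety of positive dimension. We choose a very ample line bundle $\sh L_0$ such that $\omega_Z\otimes\sh L_0^4$ is ample, and a section $s_0$ of $\sh L_0^5$ with smooth zero divisor. The cyclic cover $\rho_0:Z'\to Z$ given by $y_0^5=s_0$ is a smooth projective variety with ample canonical bundle $\rho_0^*(\omega_Z\otimes\sh L_0^4)$. The group $\mu$ acts by scaling $y_0$. Since $(\rho_{0*}\OO_{Z'})^\mu=\OO_Z$, the functor $\rho_0^*:D^b(Z)\to D^b_\mu(Z')$ is fully faithful. We put
\[
Y=Z\times(\PP^1)^n,\qquad W=Z'\times C^n,
\]
and let $\Gamma=\mu^{n+1}$ act on $W$ factorwise. The external product of the kernel of $\rho_0^*$ with $n$ copies of $\sh U$ defines a functor $\Phi_W:D^b(Y)\to D^b_\Gamma(W)$ with
\[
\Phi_W(\sh E_0\boxtimes\dots\boxtimes\sh E_n)=\rho_0^*\sh E_0\boxtimes\Phi_C\sh E_1\boxtimes\dots\boxtimes\Phi_C\sh E_n.
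\]
By \ref{criterion} and the K\"unneth formula, it is fully faithful. We fix a configuration $u_0,\dots,u_n$ with group of relations $G$. For $c\in\F^{n+1}$ we let $\Phi_c:D^b(Y)\to D^b_G(W)$ be $\Phi_W(-)\otimes\xi^c$ followed by restriction to $G$.

If $Z$ is a point, we delete $u_0$ and drop the index $0$ everywhere. This preserves the properties of being terminal, blocking and separated.
\end{sub}

\begin{proposition}\label{stack}
If the configuration is blocking, then every $\Phi_c$ is fully faithful. If $c_1,\dots,c_k$ are separated, then the images of the $\Phi_{c_a}$ are pairwise completely orthogonal.
\end{proposition}

\begin{proof}
By \eqref{restriction} we have
\[
\Hom^\bullet_G(\Phi_c\sh E,\Phi_{c'}\sh F)=\bigoplus_{t\in c'-c+G^\perp}\Hom^\bullet_\Gamma(\Phi_W\sh E,\Phi_W\sh F\otimes\xi^t).
\]
We claim that the summand of an acyclic $t$ vanishes. It suffices to check this for external products $\sh E$ and $\sh F$. If $t_i=1$ with $i\geq1$, then the summand has the K\"unneth factor $\Hom^\bullet_\mu(\Phi_C\sh E_i,\Phi_C\sh F_i\otimes\xi)$, which is zero by Proposition \ref{curve}.

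For $c=c'$ and a blocking configuration only $t=0$ remains, so $\Phi_c$ is fully faithful because $\Phi_W$ is. For $c=c_a$ and $c'=c_b$ with $a\neq b$ no summand remains.
\end{proof}

\begin{sub}\label{globalize}
From now on let the configuration be terminal. By \ref{toricquotient}, $\A^{n+1}/G$ is a terminal affine toric variety $U_\sigma$, where $\sigma$ is a simplicial cone. It maps to $\A^{n+1}/\Gamma\simeq\A^{n+1}$. We explain how toric modifications of $U_\sigma$ induce modifications of $W/G$.

The variety $W$ is the cover of $B=W/\Gamma\simeq Z\times(\PP^1)^n$ given by the equations $y_i^5=s_i$. Here $s_i$ is a section of $\sh L_i^5$ on the $i$-th factor, with $\sh L_i=\OO(1)$ and $s_i=f$ for $i\geq1$. Near any point of the $i$-th factor we can trivialize $\sh L_i$ such that $ds_i\neq0$. This is automatic at a zero of $s_i$, and elsewhere it is achieved by multiplying $s_i$ by the fifth power of a suitable unit. Thus $B$ is covered by open sets $B'$ on which
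\[
s=(s_0,\dots,s_n):B'\longrightarrow\A^{n+1}
\]
is a smooth morphism.

Let $\Sigma$ be a fan subdividing $\sigma$, with toric variety $U_\Sigma$. A change of trivializations multiplies $s$ by $h^5$, where $h$ is a map to $(\C^*)^{n+1}$. Letting $h$ act on $U_\Sigma$ through the torus $(\C^*)^{n+1}/G$, we glue the schemes $B'\times_{\A^{n+1}}U_\Sigma$ to a normal toroidal variety $X_\Sigma$. We have $X_\sigma=W/G$, and a refinement of fans induces a proper birational toroidal morphism. Locally on the target, this morphism is a smooth base change of the toric one. Hence smoothness, terminality, quotient singularities and inequalities between canonical divisors pass from the $U_\Sigma$ to the $X_\Sigma$. So does projectivity of morphisms, because the pullbacks of a relatively ample torus invariant divisor glue.
\end{sub}

\begin{proposition}\label{resolution}
If the configuration is terminal, then $W/G$ has a projective resolution $X$ of general type which admits a fully faithful functor $D^b_G(W)\to D^b(X)$.
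\end{proposition}

\begin{proof}
Let $\Sigma_0,\dots,\Sigma_m=\sigma$ be the fans of \ref{mmp}. Then $X=X_{\Sigma_0}$ is a projective resolution of $W/G$.

Every nonzero $g\in G$ has at least two nonzero entries, so its fixed locus in $W$ has codimension at least two. Hence $W\to W/G$ is \'etale in codimension one. It follows that $K_{W/G}$ is ample, and that $[W/G]$ is the canonical stack of $W/G$. Since $W/G$ is terminal, $K_X$ is the sum of the pullback of $K_{W/G}$ and an effective $\Q$-divisor. Thus $X$ is of general type.

Now consider one step $X_{\Sigma_j}\dashrightarrow X_{\Sigma_{j+1}}$. Its centre, i.e.\ the image of the exceptional locus under the contraction, is locally smooth over the toric centre. So it is a disjoint union of normal varieties, and we perform the modification over one of them at a time. By \ref{mmp}, the exceptional locus over such a component is an irreducible family of varieties of Picard number one. Therefore each of these modifications is a toroidal divisorial contraction or a toroidal flip, and it decreases the canonical divisor. Theorem \ref{kawamata} applies to each of them. The composite of the resulting functors embeds $D^b([W/G])$ into $D^b(X)$.
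\end{proof}

\section{The main theorem}\label{mainsection}

\begin{theorem}\label{main}
Let $Z$ be a smooth projective variety, possibly a point.
\begin{enumerate}[(i)]
\item There exist a smooth projective variety $X$ of general type with $\dim X=\dim Z+90$ and a fully faithful functor $D^b(Z\times(\PP^1)^{90})\to D^b(X)$.
\item For every $k\geq1$ there exist an integer $n$, independent of $Z$, and a smooth projective variety $X$ of general type with $\dim X=\dim Z+n$, such that $D^b(X)$ contains $k$ pairwise completely orthogonal admissible subcategories equivalent to $D^b(Z\times(\PP^1)^n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{existence} we can choose a terminal blocking configuration with separated vectors $c_1,\dots,c_k$, where in case (i) we take $n=90$, $k=1$ and $c_1=0$. Proposition \ref{stack} gives $k$ fully faithful functors $D^b(Z\times(\PP^1)^n)\to D^b_G(W)$ with completely orthogonal images. We compose them with the functor of Proposition \ref{resolution}. Finally, $\dim X=\dim W=\dim Z+n$.
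\end{proof}

\begin{corollary}
For every $n\geq90$ there exist a smooth projective variety $X$ of general type and dimension $n$, with $H^i(X,\OO_X)=0$ for $i>0$, and a fully faithful functor $D^b((\PP^1)^n)\to D^b(X)$. In particular, equidimensional embeddings preserve neither the Kodaira dimension nor uniruledness, and the answer to \cite[Question 2.6]{Kaw17} is negative.
\end{corollary}

\begin{proof}
Take $Z=(\PP^1)^{n-90}$ in Theorem \ref{main} (i). Up to shift, $\OO_W$ is the image of $\OO_Z\boxtimes\OO(-1)^{\boxtimes90}$ under $\Phi_0$, so it is exceptional in $D^b_G(W)$. As quotient singularities are rational, we get $H^\bullet(X,\OO_X)=H^\bullet(W,\OO_W)^G=\C$.
\end{proof}

\begin{remark}
Multiplying source and target by an abelian variety, we obtain equidimensional embeddings in dimension $n$ with $\kappa(Y)=-\infty$ and $\kappa(X)=m$, for all $90\leq m\leq n$. The number $90$ comes from a crude count, and we do not determine the least dimension in which the Kodaira dimension can jump.
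\end{remark}

\section{Some remarks on sources which are not uniruled}\label{nonuniruled}

In this section $\Phi:D^b(Y)\to D^b(X)$ is any fully faithful functor between smooth projective varieties of dimension $d\geq1$. We denote by $p$ and $q$ the projections from $X\times Y$ to $X$ and $Y$. Subscripts $x$ and $y$ denote restrictions to their fibres.

\begin{sub}\label{nu}
Let $\sh P\in D^b(X\times Y)$ be the dual of the kernel of $\Phi$. The left adjoint $\Phi^*$ has kernel $\sh P\otimes p^*\omega_X[d]$ and the right adjoint $\Phi^!$ has kernel $\sh P\otimes q^*\omega_Y[d]$ \cite[Proposition 5.9]{Huy06}. The two counits yield a natural transformation
\[
\nu:\ \Phi^!\xleftarrow{\ \sim\ }\Phi^*\Phi\Phi^!\longrightarrow\Phi^*,
\]
see also \cite{Voe20}. It is an isomorphism on the image of $\Phi$. By the triangle identities, $\Phi(\nu_{\sh F})$ is the composite of counit and unit
\begin{equation}\label{factor}
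\Phi\Phi^!\sh F\longrightarrow\sh F\longrightarrow\Phi\Phi^*\sh F.
\end{equation}
The counits are induced by morphisms of kernels \cite{AL12}. So, up to twist and shift, $\nu$ is induced by a nonzero morphism
\[
\theta:\sh P\longrightarrow\sh P\otimes\sh L,\qquad\sh L=p^*\omega_X\otimes q^*\omega_Y^{-1}.
\]
\end{sub}

\begin{sub}
Let $\pi:T\to X\times Y$ be the total space of $\sh L$ and let $\lambda$ be the tautological section of $\pi^*\sh L$. We define $\widetilde{\sh P}\in D^b(T)$ as the cone of
\[
\lambda-\pi^*\theta:\ \pi^*(\sh P\otimes\sh L^{-1})\longrightarrow\pi^*\sh P.
\]
We have $\pi_*\pi^*\sh P=\bigoplus_{j\geq0}\sh P\otimes\sh L^{-j}$. The direct image of $\lambda-\pi^*\theta$ is split injective, and its cokernel is the map $(\theta^j)_j$ to $\sh P$. Hence $\pi_*\widetilde{\sh P}\simeq\sh P$, and multiplication by $\lambda$ corresponds to $\theta$. In particular, the support $S$ of $\widetilde{\sh P}$ is finite over $X\times Y$.
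\end{sub}

\begin{lemma}\label{dominant}
The set $S\setminus\{\lambda=0\}$ has dense image in $Y$.
\end{lemma}

\begin{proof}
Let $\Psi:D^b(Y)\to D^b(X)$ be the functor with kernel $\sh P$. By Grothendieck duality, $\Psi(\sh F)\simeq\Phi(\sh F^\vee\otimes\omega_Y[d])^\vee$, so $\Psi$ is fully faithful. Thus $\Hom^\bullet(\sh P_y,\sh P_y)\simeq\bigwedge^\bullet T_yY$. The part of degree $d$ is spanned by $\Psi(\tau)$, where $\tau$ is a generator of $\Ext^d(\OO_y,\OO_y)$.

By Serre duality, the graded space $\Hom^\bullet(\sh P_y,\sh P_y\otimes\omega_X)$ lies in degrees $0,\dots,d$, and its dimension in each degree is independent of $y$. So the cohomology sheaves of $q_*R\mathcal{H}om(\sh P,\sh P\otimes\sh L)$ are locally free, commute with base change and vanish in negative degrees. Therefore $\theta$ is a nonzero section of a line bundle on $Y$, and $\theta_y\neq0$ for general $y$. Again by Serre duality,
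\begin{equation}\label{trace}
\tr(\theta_y\circ\Psi(\tau))\neq0\quad\text{in }H^d(X,\omega_X)\text{ for general }y.
\end{equation}

Suppose that over some nonempty affine open set $V\subset Y$ the support $S$ lies in the zero section. Over $V$ we can then represent $\widetilde{\sh P}$ by a bounded complex of coherent sheaves annihilated by a power of $\lambda$. Its direct image is a complex $\sh Q$ on $X\times V$ which represents $\sh P$, and on which $\theta$ is a nilpotent map of complexes. The subcomplexes $\ker\theta^j$ form a finite filtration of $\sh Q$, and $\theta$ induces zero on the graded pieces.

For $y\in V$ choose a finite locally free resolution $\sh R$ of $\OO_y$ on $V$, and represent $\tau$ by a map of complexes $\sh R\to\sh R[d]$. Then $\sh P_y\simeq p_*(\sh Q\otimes q^*\sh R)$ is a filtered complex with perfect graded pieces. The composite $\theta_y\circ\Psi(\tau)$ is a filtered map which is zero on the graded pieces. The trace of a filtered map is the sum of its traces on the graded pieces \cite[V.3.7]{Ill71}. This contradicts \eqref{trace}.
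\end{proof}

\begin{lemma}\label{nonnef}
If $Y$ is not uniruled, then there is a countable union $N$ of proper closed subsets of $Y$ with the following property. Every irreducible curve $c\not\subset N$ has $K_Y\cdot c\geq0$, and the inequality is strict if $c$ meets $N$.
\end{lemma}

\begin{proof}
By \cite{BDPP13}, $K_Y$ is pseudo-effective. Fix an ample divisor $H$, and let $N$ be the union of the stable base loci of the big $\Q$-divisors $K_Y+\varepsilon H$ for rational $\varepsilon>0$. For each $\varepsilon$ there is an effective $D_\varepsilon\sim_\Q K_Y+\varepsilon H$ which does not contain $c$. Hence $K_Y\cdot c=\lim_{\varepsilon\to0}D_\varepsilon\cdot c\geq0$.

On a smooth variety, a big divisor has positive asymptotic multiplicity at every point of its restricted base locus \cite[Proposition 2.8]{ELMNP06}. So for $y\in c\cap N$ there is $\delta>0$ with $\operatorname{mult}_yD_\varepsilon\geq\delta$ for all small $\varepsilon$. This gives $K_Y\cdot c\geq\delta$.
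\end{proof}

\begin{theorem}\label{points}
Let $\Phi:D^b(Y)\to D^b(X)$ be an equidimensional embedding. If $Y$ is not uniruled, then $\OO_x$ belongs to the image of $\Phi$ for all $x$ in a dense open subset of $X$.
\end{theorem}

\begin{proof}
Call a point of $S$ \emph{good} if $\lambda$ does not vanish there and its image in $Y$ is not in $N$. By Lemma \ref{dominant} there is a good point. Let $x$ be its image in $X$, and let $S'$ be the connected component of the fibre $S_x$ which contains it. The set $S_x$ is finite over $Y$, and on it $\lambda$ is a section of the pullback of $\omega_Y^{-1}$.

Let $c\subset S'$ be an irreducible curve containing a good point. Then $\lambda|_c\neq0$, so the pullback of $K_Y$ to $c$ has degree at most zero, with equality only if $\lambda$ has no zeros on $c$. By Lemma \ref{nonnef} this degree is at least zero, with equality only if the image of $c$ misses $N$. So all points of $c$ are good. Any two points of $S'$ are joined by a chain of curves, hence $\lambda$ vanishes nowhere on $S'$.

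The object $\widetilde{\sh P}_x$ has support $S_x$, so it has a nonzero direct summand supported on $S'$. Multiplication by $\lambda$ respects this decomposition and is invertible on that summand. Pushing forward to $Y$, we find a nonzero $\sh E\in D^b(Y)$ whose identity factors through $\nu_{\OO_x}:\Phi^!\OO_x\to\Phi^*\OO_x$. By \eqref{factor}, the identity of $\Phi\sh E$ factors through $\OO_x$. As $\OO_x$ is indecomposable, $\Phi\sh E\simeq\OO_x$.

Finally, $\OO_x$ lies in the image of $\Phi$ if and only if the Fourier--Mukai kernel of the cone of $\Phi\Phi^!\to\operatorname{id}$ restricts to zero on $x\times X$. This is an open condition on $x$.
\end{proof}

\begin{remark}
It follows that the orthogonal complements of the image of $\Phi$ are supported on a proper closed subset of $X$. In particular, a semi-orthogonal decomposition of $D^b(X)$ has at most one component equivalent to the derived category of a non-uniruled smooth projective variety of dimension $\dim X$, in contrast to Theorem \ref{main} (ii). We do not know whether $\kappa(X)=\kappa(Y)$ holds whenever $Y$ is not uniruled.
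\end{remark}

\section*{Appendix: Toric modifications}
\setcounter{theorem}{0}
\renewcommand{\thesection}{A}

We recall the facts needed in Section \ref{quotients}. References for the toric material are \cite{Rei83}, \cite{FS04} and \cite[Chapters 11 and 15]{CLS11}.

\begin{sub}[\bf Abelian quotients]\label{toricquotient}
For $G\subset\mu^{n+1}$, the quotient $\A^{n+1}/G$ is the toric variety $U_\sigma$ of the positive orthant $\sigma$ with respect to the lattice
\[
\Z^{n+1}+\sum_{g\in G}\Z\cdot\tfrac15(\bar g_0,\dots,\bar g_n).
\]
The lattice points of $\sigma$ are the vectors $\frac15\bar g+v$ with $g\in G$ and $v\in\Z_{\geq0}^{n+1}$. Assume that $\sum\bar g_i\geq6$ for all nonzero $g\in G$. Then every lattice point of $\sigma$, apart from $0$ and the standard basis vectors, has coordinate sum greater than $1$. So the standard basis vectors are primitive, and $U_\sigma$ is terminal.
\end{sub}

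\begin{sub}[\bf The minimal model program]\label{mmp}
Let $U_\sigma$ be as above and choose a projective toric resolution $U_{\Sigma_0}\to U_\sigma$. The toric minimal model program over $U_\sigma$ yields a finite sequence of divisorial contractions and flips of simplicial toric varieties
\[
U_{\Sigma_0}\dashrightarrow U_{\Sigma_1}\dashrightarrow\dots\dashrightarrow U_{\Sigma_m}.
\]
Each step decreases the canonical divisor, and $K_{U_{\Sigma_m}}$ is nef over $U_\sigma$. For each extremal contraction involved, including the two contractions of a flip, the exceptional locus and its image are orbit closures. The reduced fibres over this image are irreducible, of constant dimension and of Picard number one.

By the negativity lemma, all exceptional divisors of $U_{\Sigma_m}\to U_\sigma$ have discrepancy at most zero. As $U_\sigma$ is terminal, there are none. So $\Sigma_m$ has the same rays as the simplicial cone $\sigma$, and therefore $U_{\Sigma_m}=U_\sigma$.
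\end{sub}

\begin{sub}[\bf Derived categories]
A variety $V$ with quotient singularities has a \emph{canonical stack} $\sh V$. This is the smooth Deligne--Mumford stack with coarse space $V$ which is isomorphic to $V$ in codimension one. As in \cite[Definition 4.1]{Kaw05}, a \emph{toroidal divisorial contraction} is a projective birational toroidal morphism whose exceptional locus is a prime divisor. A \emph{toroidal flip} is a pair $V\to V^0\leftarrow V^+$ of small projective birational toroidal morphisms of relative Picard number one such that $V\dashrightarrow V^+$ is not an isomorphism. We need the following theorem only for the zero boundary.
\end{sub}

\begin{theorem}[{Kawamata \cite[Theorem 4.2 (2), (3)]{Kaw05}}]\label{kawamata}
Let $V\dashrightarrow V^+$ be a toroidal divisorial contraction or a toroidal flip between toroidal varieties with quotient singularities. Assume that $K_V\geq K_{V^+}$ after pullback to a common toroidal resolution. Then there is a fully faithful functor $D^b(\sh V^+)\to D^b(\sh V)$ between the derived categories of the canonical stacks.
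\end{theorem}

\end{document}
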